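# Renormalization at all irrational rotations and the sharp size of its stable manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goncharuk and Yampolsky proved that renormalization of conformal maps of a sufficiently wide annulus is hyperbolic at rotations with bounded Brjuno sum, and that the stable manifolds are conjugacy classes. For an annulus of any width, we construct a renormalization operator that is hyperbolic, with the same constants, at all irrational rotations. It has an analytic stable manifold at a rotation if and only if the angle is a Brjuno number, and we give matching upper and lower bounds for the size of this manifold. We also prove that an irrational Arnold tongue is analytic everywhere in the space of analytic circle diffeomorphisms if and only if its rotation number satisfies Herman's condition.

## 1. Introduction

### 1.1. Setting

Put $\Pi_\varepsilon=\{|\operatorname{Im}z|<\varepsilon\}$, $R_\alpha(z)=z+\alpha$ and $T=R_1$. Let $\mathcal E_\varepsilon$ be the space of 1-periodic functions holomorphic on $\Pi_\varepsilon$ and continuous on its closure, with the sup norm $\|\cdot\|_\varepsilon$. Write $\mathcal E_\varepsilon=\mathbb C\oplus V_\varepsilon$, where $V_\varepsilon$ consists of the functions of mean zero. Maps of the annulus are represented by their lifts in $\mathcal D_\varepsilon=\mathrm{id}+\mathcal E_\varepsilon$.

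*Real* means commuting with complex conjugation. A *circle diffeomorphism* is a real $f\in\mathcal D_\varepsilon$ with $f'>0$ on $\mathbb R$. Its rotation number is $\rho(f)=\lim f^n(0)/n$.

Let $\alpha\in(0,1)$ be irrational, with convergents $p_n/q_n$, where $(p_{-1},q_{-1})=(1,0)$ and $(p_0,q_0)=(0,1)$. Put $\alpha_0=\alpha$, $1/\alpha_n=a_{n+1}+\alpha_{n+1}$ with $a_{n+1}=\lfloor1/\alpha_n\rfloor$, $\beta_{-1}=1$ and $\beta_n=\alpha_0\cdots\alpha_n$. Define
$$\Phi(\alpha)=\sum_{n\ge0}\beta_{n-1}\log\frac1{\alpha_n},\qquad B_n(\alpha)=\sum_{k\ge n}\frac{\log q_{k+1}}{q_k}.$$
The number $\alpha$ is *Brjuno* if $B_0(\alpha)<\infty$. The functions $\Phi$ and $B_0$ differ by a bounded amount.

Let $r_\alpha(y)=e^y$ for $y\le\log\frac1\alpha$, and $r_\alpha(y)=\frac1\alpha(y-\log\frac1\alpha+1)$ otherwise. *Herman's condition* $\alpha\in\mathcal H$ says that for every $m$ there is $n\ge m$ with
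$$r_{\alpha_{n-1}}\circ\dots\circ r_{\alpha_m}(0)\ge\Phi(\alpha_n).$$

For each real $\varphi\in V_\varepsilon$ with $1+\varphi'>0$ on $\mathbb R$, there is a unique real $t=t_\alpha(\varphi)$ with $\rho(\mathrm{id}+t+\varphi)=\alpha$. The graph of $t_\alpha$ is the *Arnold tongue* of $\alpha$.

### 1.2. Previous results

Yoccoz [Y] proved that a circle diffeomorphism with rotation number $\alpha$ is analytically conjugate to $R_\alpha$ if it is univalent on $\Pi_\varepsilon$ with $2\pi\varepsilon>\Phi(\alpha)+\mathrm{const}$. He also proved that every analytic circle diffeomorphism with rotation number $\alpha$ is analytically conjugate to $R_\alpha$ if and only if $\alpha\in\mathcal H$.

Risler [R] proved that for Brjuno $\alpha$ the complex maps near $R_\alpha$ that are conjugate to it form an analytic hypersurface. He deduced that the tongue is analytic near $R_\alpha$ for Brjuno $\alpha$, and analytic everywhere for $\alpha\in\mathcal H$. For general irrational $\alpha$, tongues are $C^1$ (Slammert; see [GY23]).

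The Main Theorem of Goncharuk and Yampolsky [GY22] gives, for large $\varepsilon$, an analytic renormalization operator on $\mathcal D_\varepsilon$. It is hyperbolic on $\{R_\alpha:\Phi(\alpha)<C\}$ provided that $\varepsilon>c_1C+c_2$, with unspecified universal constants $c_1,c_2$. The stable manifolds are Risler's hypersurfaces, and they have uniform size on this set. The recent paper [GY26] treats every $\varepsilon$, for rotation numbers of type bounded by a fixed constant.

### 1.3. New results

The relevant arithmetic quantity is
$$S(\alpha,\ell)=\sup_{n\ge0}\;q_n\big(B_n(\alpha)-2\pi\ell\big)_+,\qquad \ell>0.$$
It is finite exactly when $\alpha$ is Brjuno.

**Theorem A.** Let $\varepsilon>\delta>0$. There are $c>0$, an open set $\mathcal U\subset\mathcal D_\varepsilon$, and a real holomorphic renormalization operator $\mathcal R:\mathcal U\to\mathcal D_\varepsilon$ with relatively compact image, with the following properties. The set $\mathcal U$ contains $R_\alpha$ for all $\alpha\in(0,1)$ outside a closed set of rationals, and $\mathcal R$ preserves the set of irrational rotations. For every irrational $\alpha\in(0,1)$:

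**(a)** $D\mathcal R(R_\alpha)$ preserves the splitting $\mathbb C\oplus V_\varepsilon$. It expands $\mathbb C$ by a factor at least $16$ and has norm at most $1/2$ on $V_\varepsilon$. The complex rotations form the unstable manifold.

**(b)** If $\alpha$ is Brjuno, $t_\alpha$ extends holomorphically to the ball $\|\varphi\|_\varepsilon<c\,e^{-S(\alpha,\varepsilon-\delta)}$. Every $f$ on its graph $\mathcal V_\alpha$ is analytically conjugate to $R_\alpha$, is infinitely renormalizable, and satisfies
$$\|\mathcal R^nf-\mathcal R^nR_\alpha\|_\varepsilon\le2^{-n}\qquad(n\ge1).$$
For $f$ sufficiently close to $R_\alpha$, the following are equivalent:

1. $f\in\mathcal V_\alpha$;
2. $f$ is infinitely renormalizable with the combinatorics of $\alpha$ (see §6.1);
3. $f\circ\xi=\xi\circ R_\alpha$ for a continuous $\xi:\mathbb R\to\Pi_{\varepsilon/2}$ commuting with $T$.

In that case $\xi$ can be chosen univalent on $\Pi_{3\varepsilon/4}$, with $\xi(0)=0$.

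**(c)** If $\alpha$ is not Brjuno, no complex submanifold of codimension one through $R_\alpha$ consists of infinitely renormalizable maps.

The operator is the cylinder renormalization of [GY22], with a different uniformizing chart and, as in [GY26], a fixed number of continued fraction steps. Parts (a) and (c) are compatible because $\mathcal U$ is not a uniform neighbourhood of the irrational rotations.

Let $\kappa(\alpha,\varepsilon)$ be the supremum of the radii $r\in[0,\varepsilon]$ such that $t_\alpha$ extends holomorphically from the real ball $\|\varphi\|_\varepsilon<r$ to the complex ball.

**Theorem B.** For $\varepsilon>\delta>0$ there are $c,C>0$ such that for every irrational $\alpha$,
$$c\,e^{-S(\alpha,\varepsilon-\delta)}\le\kappa(\alpha,\varepsilon)\le C\,e^{-S(\alpha,\varepsilon+\delta)}.$$
In particular, the tongue is analytic at $R_\alpha$ if and only if $\alpha$ is Brjuno.

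By Lemma 6.3, the upper bound also limits the ball over which a stable manifold can be an analytic graph.

**Corollary.** Let $b_*=\inf B_0$ and $D>b_*$. Then $\inf\{\kappa(\alpha,\varepsilon):B_0(\alpha)\le D\}$ is positive if $2\pi\varepsilon>D-b_*$, and zero if $2\pi\varepsilon<D-b_*$.

So the hypothesis $\varepsilon>c_1C+c_2$ of [GY22] is needed only for the leaves to have uniform size, and for that purpose the optimal constant is $c_1=1/2\pi$.

**Theorem C.** The function $t_\alpha$ is real-analytic on its whole domain, for every $\varepsilon>0$, if and only if $\alpha\in\mathcal H$.

The "if" parts of Theorems B and C are Risler's, and the qualitative content of Theorem A(b) for wide annuli is in [GY22]. To my knowledge the following are new: hyperbolicity with no arithmetic condition, the non-existence of stable manifolds at non-Brjuno rotations, the two-sided size estimate, and the two converses to Risler's theorems. The non-analyticity statements concern the full space $V_\varepsilon$, not a prescribed finite-dimensional family.

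The negative results come from one observation. The Möbius vector fields $a+b\cos2\pi x$ with $a^2-b^2=1$ form a connected complex curve, whose two real branches rotate the circle in opposite directions. An analytic function that vanishes on one branch vanishes on the other. We carry this curve from a deep renormalization level to the top level by a holomorphic version of Yoccoz's inverse renormalization [Y].

## 2. Arithmetic

We use the following standard facts:
$$\beta_n=|q_n\alpha-p_n|\in\Big(\frac1{2q_{n+1}},\frac1{q_{n+1}}\Big),\qquad \frac1{\beta_{n-1}}=q_n+q_{n-1}\alpha_n,\qquad \alpha=\frac{p_n+p_{n-1}\alpha_n}{q_n+q_{n-1}\alpha_n}.$$
Also $\alpha_n\alpha_{n+1}<1/2$, $q_{n+2}\ge2q_n$, $q_n\ge2^{(n-1)/2}$, and $\operatorname{dist}(k\alpha,\mathbb Z)\ge\beta_n$ for $0<|k|<q_{n+1}$. In particular,
$$\sum_{k\ge n}\frac{\log 2q_k}{q_k}\le C\,\frac{\log 2q_n}{q_n}.\tag{1}$$
Since $\beta_{k-1}\ge(1-\alpha_k)/q_k$ and $1/\alpha_k\ge q_{k+1}/(2q_k)$, we have $\beta_{k-1}\log\frac1{\alpha_k}\ge(\log q_{k+1}-\log2q_k-1)/q_k$. Summing over $k\ge n$ gives
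$$\beta_{n-1}\Phi(\alpha_n)\ge B_n(\alpha)-C\,\frac{\log 2q_n}{q_n}.\tag{2}$$

For integers $K\ge1$ put
$$\omega(K)=\min\Big(1,\min_{0<k<K}|e^{2\pi ik\alpha}-1|\Big),\qquad y(K)=\log\frac{K^2}{\omega(K)}.$$
For $x\ge0$ let $K(x)=\max\{K:y(K)\le x\}$.

**Lemma 2.1.** For every $\delta>0$ there is $C_\delta>0$ such that for all Brjuno $\alpha$ and all $\ell>0$,
$$\int_{S(\alpha,\ell)+C_\delta}^\infty\frac{dx}{K(x)}\le2\pi\Big(\ell+\frac\delta8\Big).$$

*Proof.* Write $S=S(\alpha,\ell)$. Since $K\ge K(x)$ exactly when $y(K+1)>x$, the integral equals
$$\sum_{K\ge1}\big(y(K+1)-S-C_\delta\big)_+\Big(\frac1K-\frac1{K+1}\Big).$$
For $q_k\le K<q_{k+1}$ we have $y(K+1)\le2\log(K+1)+\log q_{k+1}$. So the sum is at most
$$\sum_K\frac{(2\log(K+1)-C_\delta)_+}{K(K+1)}+\sum_k(\log q_{k+1}-S)_+\Big(\frac1{q_k}-\frac1{q_{k+1}}\Big).$$
The first sum tends to $0$ as $C_\delta\to\infty$. If $n$ is the first index with $\log q_{n+1}>S$, the second is at most $B_n-S/q_n\le2\pi\ell$. ∎

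## 3. The lower bound in Theorem B

We use a slowly convergent KAM scheme in the style of Rüssmann [Rü] and Pöschel [P].

**Proposition 3.1.** Given $\varepsilon,\delta,\theta>0$, there is $c>0$ with the following property. Let $\alpha$ be Brjuno and $0<\ell\le\varepsilon-\delta$. Then $t_\alpha$ extends holomorphically to the ball $\|\varphi\|_\varepsilon<ce^{-S(\alpha,\ell)}$ of $V_\varepsilon$. For each $\varphi$ in this ball there is a holomorphic $\xi:\Pi_{\varepsilon-\ell-\delta/2}\to\Pi_\varepsilon$ commuting with $T$ such that
$$(\mathrm{id}+t_\alpha(\varphi)+\varphi)\circ\xi=\xi\circ R_\alpha,\qquad\xi(0)=0,\qquad|\xi-\mathrm{id}|<\theta,\quad|\xi'-1|<\theta.$$
Moreover $Dt_\alpha(0)=0$.

*Proof.* We use the Banach algebra norms $[g]_s=\sum_k|\hat g_k|e^{2\pi|k|s}$, which are invariant under real translations. If $[u]_s,[v]_s\le r$, expanding the exponentials gives
$$[g\circ(\mathrm{id}+u)]_s\le[g]_{s+r},\qquad[g\circ(\mathrm{id}+u)-g\circ(\mathrm{id}+v)]_s\le[g']_{s+r}[u-v]_s.$$

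*Parameters.* Fix $N\ge16\varepsilon/\delta$, and let $\gamma>0$ be small in terms of $\varepsilon,\delta,\theta,N$. For $j\ge0$ put
$$x_j=S(\alpha,\ell)+C_\delta+N(j+1),\quad K_j=K(x_j),\quad E_j=\gamma e^{-x_j},\quad\sigma_j=\frac{N+2}{2\pi K_j}.$$
Then $E_j\le\gamma\omega(K_j)/K_j^2$. Lemma 2.1 gives $N\sum1/K_j\le2\pi(\ell+\delta/8)$, so $\sum\sigma_j\le\ell+\delta/4$. Set $s_0=\varepsilon-\delta/8$ and $s_{j+1}=s_j-\sigma_j$. Then $s_j>\varepsilon-\ell-3\delta/8$ for all $j$. The numbers
$$\eta_j=\prod_{i<j}(1+2\pi\gamma/K_i)-1$$
are bounded by some $\eta$ that tends to $0$ with $\gamma$, uniformly in $\alpha$ and $\ell$.

Choose $c$ so that $[\varphi]_{s_0}\le E_0$ on the ball. We construct $t_j$, periodic $e_j$, and entire maps $\xi_j$ commuting with $T$, such that $\xi_j(\Pi_{s_j})\subset\Pi_{s_0}$ and
$$(\mathrm{id}+t_j+\varphi)\circ\xi_j=\xi_j\circ(R_\alpha+e_j)\ \text{ on }\Pi_{s_j},\qquad[e_j]_{s_j}\le E_j,\qquad[\xi_j'-1]_{s_j+2E_j}\le\eta_j.$$
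Start with $t_0=\alpha$, $\xi_0=\mathrm{id}$ and $e_0=\varphi$.

*Inductive step.* Drop the index $j$. Split $e=\bar e+e^{\rm lo}+e^{\rm hi}$ into the modes $k=0$, $0<|k|<K$ and $|k|\ge K$. Put $t^+=t-\bar e$ and $h=\xi-\mathrm{id}$. The equation
$$d=h\circ(R_\alpha+e)-h\circ(R_\alpha+e-\bar e+d)$$
is solved by contraction on the ball $[d]_s\le E$, and its solution has $[d]_s\le2\eta E$. It gives
$$(\mathrm{id}+t^++\varphi)\circ\xi=\xi\circ(R_\alpha+e^{\rm lo}+e^{\rm hi}+d).$$

Let $u$ be the trigonometric polynomial of mean zero with $u\circ R_\alpha-u=e^{\rm lo}$. Then $[u]_s\le\gamma/K^2$ and $[u']_s\le2\pi\gamma/K$. Put $\xi^+=\xi\circ(\mathrm{id}+u)$. The conjugacy equation at the next step holds provided that
$$e^+=b+u\circ R_\alpha-u\circ(R_\alpha+e^+),\qquad b=(e^{\rm lo}+e^{\rm hi}+d)\circ(\mathrm{id}+u)-e^{\rm lo}.$$
Estimating the three contributions to $b$ separately, we get for small $\gamma$
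$$[b]_{s-\sigma}\le\big(2\pi\gamma+e^{-N-2+2\pi\gamma}+2\eta\big)E\le\tfrac12e^{-N}E.$$
As $[u']_s\le1/2$, the equation for $e^+$ is solved by contraction on the ball $[e^+]_{s-\sigma}\le e^{-N}E=E^+$. The conditions on $\xi^+$ follow from the chain rule and the inequality $2E^++[u]_s\le\sigma$.

*Limit.* We have $|\xi_{j+1}-\xi_j|\le2\gamma/K_j^2$ on $\Pi_{s_{j+1}}$, and $|t_{j+1}-t_j|\le E_j$. The limits therefore exist and satisfy $(\mathrm{id}+t+\varphi)\circ\xi=\xi\circ R_\alpha$ on $\Pi_{\varepsilon-\ell-3\delta/8}$. Both $\xi-\mathrm{id}$ and $\xi'-1$ are $O(\gamma)$. By Rouché's theorem $\xi$ has a zero $z_0=O(\gamma)$, and we replace $\xi$ by $\xi(\cdot+z_0)$.

Every step is holomorphic in $\varphi$ and preserves reality. So $t$ is holomorphic and equals $t_\alpha$ on real $\varphi$. Averaging the conjugacy equation gives $t-\alpha=-\int_0^1\varphi\circ\xi=O(\theta\|\varphi\|_\varepsilon)$ for small $\theta$. Since $\theta$ is arbitrary, $Dt_\alpha(0)=0$. ∎

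Taking $\ell=\varepsilon-\delta$ proves the lower bound in Theorem B.

## 4. A gluing lemma

Both renormalization and its inverse turn a commuting pair of maps into a map of the annulus. For $\Delta>0$ put
$$|u|_\Delta=\sup|u(z)|\,e^{\Delta-|\operatorname{Im}z|},$$
where the supremum is over the domain of $u$. Define the rectangles
$$Q(a,b)=\{-a<\operatorname{Re}z<1+a\}\cap\Pi_{\Delta+b},\qquad Q'(a,b)=\{|\operatorname{Re}z|<a\}\cap\Pi_{\Delta+b}.$$

**Lemma 4.1.** Given $w,d>0$, there are $c_*,C_*>0$, independent of $\Delta$, with the following properties.

**(a)** Let $P$ be holomorphic on $Q'(4w,d)$ with $|P-T|_\Delta<c_*$. There is a holomorphic map $\Xi$ on $Q(3w,d/2)$ with
$$\Xi(0)=0,\quad|\Xi'-1|<\tfrac12,\quad|\Xi-\mathrm{id}|_\Delta\le C_*|P-T|_\Delta,\quad\Xi\circ T=P\circ\Xi\ \text{ on }Q'(3w,d/2).$$
It depends holomorphically on $P$, and is real if $P$ is.

**(b)** Let $F$ be holomorphic on $Q(4w,d)$ and commute with $P$ near $0$. Suppose that
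$$\nu=|P-T|_\Delta+|F-R_\vartheta|_\Delta<c_*$$
for some $\vartheta$ with $|\operatorname{Re}\vartheta|\le w$ and $|\operatorname{Im}\vartheta|<c_*$. Then $\Xi^{-1}F\Xi$ is defined on $Q(w,d/4)$ and determines a map $f=\mathrm{Gl}(P,F)\in\mathcal D_\Delta$ with $|f-R_\vartheta|_\Delta\le C_*\nu$. If $P,F$ depend holomorphically on a parameter, so does $f$.

**(c)** Suppose also that $P=Z^{-1}P_0Z$ and $F=Z^{-1}F_0Z$ on the real parts of their domains. Here $Z,P_0,F_0$ are increasing diffeomorphisms of $\mathbb R$, the maps $P_0,F_0$ commute with each other and with a nontrivial translation, and $\rho(P_0)>0$. Then $f$ is a circle diffeomorphism and $\rho(f)=\rho(F_0)/\rho(P_0)$.

*Proof.* (a) Write $Q=Q(7w/2,3d/4)$ and $Q'=Q'(7w/2,3d/4)$. Given a bounded holomorphic $u$ on $Q'$, we first solve $h(z+1)-h(z)=u(z)$ with $h$ holomorphic on $Q$.

Take a smooth real function $\chi$ of $\operatorname{Re}z$, equal to $0$ for $\operatorname{Re}z\le-w/2$ and to $1$ for $\operatorname{Re}z\ge w/2$. On $Q$ put
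$$h_0(z)=\sum_{j\ge1}(\chi u)(z-j)-\sum_{j\ge0}((1-\chi)u)(z+j),$$
$$k(z)=\iint_{Q'}(u\,\bar\partial\chi)(y)\cot\pi(z-y)\,dA(y).$$
Terms whose cutoff factor vanishes are read as zero, so the sums have boundedly many terms. The function $h_0$ solves the difference equation, $k$ is 1-periodic, and
$$\bar\partial h_0=\sum_{j\in\mathbb Z}(u\,\bar\partial\chi)(\cdot+j)=\bar\partial k.$$
Thus $Iu=h_0-k-(h_0-k)(0)$ is a holomorphic solution vanishing at $0$.

The kernel $\cot\pi(z-y)-\cot\pi(-y)$ of $k(z)-k(0)$ has uniformly bounded $L^1$ norm on unit squares. It is $O(e^{-2\pi(|\operatorname{Im}y|-|\operatorname{Im}z|)})$ when $|\operatorname{Im}y|\ge|\operatorname{Im}z|+1$. Integrating it against $e^{|\operatorname{Im}y|-\Delta}$ gives $|Iu|_\Delta\le C(w)|u|_\Delta$.

Now solve $h=I\big((P-T)\circ(\mathrm{id}+h)\big)$. By Cauchy's estimates, for small $c_*$ the right side is a contraction of a fixed small $|\cdot|_\Delta$-ball. Its fixed point is $O(|P-T|_\Delta)$, is holomorphic in $P$, and is real if $P$ is. Put $\Xi=\mathrm{id}+h$. The bound on $\Xi'$ follows from Cauchy's estimates, and it makes $\Xi$ injective.

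(b) By Rouché's theorem, $f=\Xi^{-1}F\Xi$ is defined on $Q(w,d/4)$. Near $0$ we have
$$\Xi(f(z+1))=FP\Xi(z)=PF\Xi(z)=\Xi(f(z)+1).\tag{3}$$
So $f$ commutes with $T$ and extends to $\Pi_{\Delta+d/4}$. The estimate follows from
$$f-R_\vartheta=h-h\circ f+(F-R_\vartheta)\circ\Xi,$$
because the weights at $z$, $f(z)$ and $\Xi(z)$ are comparable. Holomorphic dependence follows from the implicit function theorem.

(c) The map $H=Z\circ\Xi$ satisfies $HT=P_0H$. This equation extends it to a diffeomorphism of $\mathbb R$ with $H(x)=\rho(P_0)x+O(1)$. The identity $Hf=F_0H$ holds on $[0,1]$, and hence on $\mathbb R$ by commutation. ∎

## 5. Obstructions to analyticity

### 5.1. Bridges

An *$\alpha$-bridge* in $\mathcal D_\Delta$ is a holomorphic family $f_\zeta\in\mathcal D_\Delta$, $\frac12<|\zeta|<2$, such that $f_\zeta$ is a circle diffeomorphism for real $\zeta$, and
$$\rho(f_\zeta)=\alpha\ \text{ for }\zeta>0,\qquad\rho(f_{-1})\ne\alpha.$$

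**Lemma 5.1.** If $f_\zeta=\mathrm{id}+\tau_\zeta+\varphi_\zeta$ is an $\alpha$-bridge, with $\varphi_\zeta\in V_\Delta$, then $t_\alpha$ has no holomorphic extension to an open set containing all the $\varphi_\zeta$.

*Proof.* The holomorphic function $\tau_\zeta-t_\alpha(\varphi_\zeta)$ would vanish for $\zeta>0$, and hence at $\zeta=-1$. ∎

Write $\mathbf B_r(\alpha,\Delta)=\{f\in\mathcal D_\Delta:|f-R_\alpha|_\Delta<r\}$. If $\Delta\ge1$ and $r\le1$, its real elements are circle diffeomorphisms, by Cauchy's estimate.

**Proposition 5.2 (inverse renormalization).** There is a universal $A\ge10$ with the following property. Let $\alpha\in(0,1)$ be irrational, and let $\Delta,\Delta'\ge1$ satisfy
$$\alpha\,e^{2\pi(\Delta+A)}\le\sinh(2\pi\alpha\Delta').\tag{4}$$
Then there is a real holomorphic map $\mathcal A:\mathbf B_1(\alpha_1,\Delta')\to\mathbf B_{1/4}(\alpha,\Delta)$ with $\rho(\mathcal Ag)=1/(a_1+\rho(g))$ for real $g$. In particular, $\mathcal A$ takes $\alpha_1$-bridges to $\alpha$-bridges.

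*Proof.* Write $g=R_{\alpha_1}+v$ and $\mu=\alpha\Delta'$. By (4),
$$\Delta+A\le\mu+\tfrac1{2\pi}\log\tfrac1\alpha,\qquad\text{so}\qquad\alpha e^{-\mu}\le e^{-\Delta-A}.\tag{5}$$
The map $P_0(z)=z+1+\alpha v(z/\alpha)=\alpha(g(z/\alpha)+a_1)$ is defined on $\Pi_\mu$ and commutes with $R_\alpha$. For real $g$ we have $\rho(P_0)=\alpha(a_1+\rho(g))>0$. We will glue the pair $(P_0,R_\alpha)$ after a Möbius change of coordinate that widens the strip.

*The coordinate.* Suppose first that $\alpha\le1/16$. Put $b=e^{-2\pi\mu}$ and define $Z$ on $\mathbb R\cup\{|\operatorname{Re}x|<1/4\}$ by
$$e^{2\pi iZ(x)}=\frac{u+b}{1+bu},\qquad u=e^{2\pi ix},\qquad Z(0)=0.$$
On $\mathbb R$ it is a diffeomorphism commuting with $T$. Its derivative is $1/X$, where
$$X(x)=1+\frac{b+\cos2\pi x}{\sinh2\pi\mu}.$$
If $\operatorname{Re}u>0$ and $|u|\le1$, then
$$0\le1-\Big|\frac{u+b}{1+bu}\Big|^2=\frac{(1-b^2)(1-|u|^2)}{|1+bu|^2}\le(1-b^2)(1-|u|^2).$$
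Together with real symmetry, this gives
$$|\operatorname{Im}Z(x)|<\mu,\qquad|\operatorname{Im}Z(x)|\le|\operatorname{Im}x|\qquad(|\operatorname{Re}x|<\tfrac14).$$
Hence $\psi(x)=\alpha v(Z(x)/\alpha)$ is defined on this whole vertical strip. By (5),
$$|\psi(x)|\le\alpha e^{-(\mu-|\operatorname{Im}Z(x)|)/\alpha}\le\min\big(\alpha,\;e^{|\operatorname{Im}x|-\Delta-A}\big).\tag{6}$$

*The pair.* By (4), on $\Pi_{\Delta+A}$ we have
$$\alpha|X(x)-1|\le2e^{2\pi(|\operatorname{Im}x|-\Delta-A)}\le2e^{|\operatorname{Im}x|-\Delta-A}.$$
So the flow $Y_s(x)$ of $X$ is defined for $x\in\Pi_{\Delta+1}$ and complex times $|s|\le2\alpha$, and it satisfies
$$|Y_s(x)-x-s|\le Ce^{|\operatorname{Im}x|-\Delta-A}.\tag{7}$$
Put $F=Y_\alpha$ and $P(x)=1+Y_{\psi(x)}(x)$. Near $0$ we have $Z\circ F=Z+\alpha$, and therefore $\psi\circ F=\psi$. Thus both $PF$ and $FP$ equal $1+Y_{\alpha+\psi(x)}(x)$ near $0$.

By (6) and (7), $|P-T|_\Delta+|F-R_\alpha|_\Delta\le Ce^{-A}$. For large $A$, Lemma 4.1 with $w=1/16$ and $d=1$ gives
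$$\mathcal Ag:=\mathrm{Gl}(P,F)\in\mathbf B_{1/4}(\alpha,\Delta).$$
For real $g$ we have $P=Z^{-1}P_0Z$ and $F=Z^{-1}R_\alpha Z$ on the real axis. Lemma 4.1(c) gives the rotation number.

If $\alpha>1/16$, then (5) gives $\Delta+1<\mu$. Take $Z=\mathrm{id}$, $P=P_0$ and $F=R_\alpha$. Estimate (6) holds on $\Pi_{\Delta+1}$, and we apply Lemma 4.1 with $w=d=1$. ∎

Put $A'=2\pi A$ and $C_1=4(A'+1)$. Since $\sinh s\ge s$ and $\sinh(s+1)\ge e^s$ for $s\ge0$, condition (4) holds whenever
$$2\pi\Delta'=r_\alpha(2\pi\Delta+A').\tag{8}$$
Note also that $r_\alpha(y)\ge y+1$ for $y\ge0$.

**Proposition 5.3.** If $\Delta\ge1$ and $2\pi\Delta<\Phi(\alpha)-C_1$, then $\mathbf B_{1/4}(\alpha,\Delta)$ contains an $\alpha$-bridge.

*Proof.* We first construct a bridge under the sole assumption $\alpha e^{2\pi(\Delta+A)}\le1$. Let $f_\zeta$ be the time-$\alpha$ map of
$$X_\zeta(x)=\frac{\zeta+\zeta^{-1}}2+\frac{\zeta-\zeta^{-1}}2\cos2\pi x.$$
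On $\Pi_{\Delta+A}$ we have $\alpha|X_\zeta|\le3e^{|\operatorname{Im}x|-\Delta-A}$. Also $\alpha\le e^{-\Delta-A}$. Hence $f_\zeta\in\mathbf B_{1/4}(\alpha,\Delta)$. For $\zeta>0$ the field is positive on $\mathbb R$ and $\int_0^1dx/X_\zeta=1$, so $\rho(f_\zeta)=\alpha$. Finally $f_{-1}=R_{-\alpha}$.

In general, put $x_0=2\pi\Delta$ and $x_{n+1}=r_{\alpha_n}(x_n+A')$. Suppose that $x_n+A'>\log(1/\alpha_n)$ for all $n$. Then
$$x_n=\log(1/\alpha_n)-(A'+1)+\alpha_nx_{n+1}.$$
Iterating and using $\sum\beta_{n-1}\le4$ gives $x_0\ge\Phi(\alpha)-C_1$, a contradiction. So the first construction applies to $(\alpha_n,x_n/2\pi)$ for some $n$. Now apply Proposition 5.2 $n$ times, using (8). ∎

### 5.2. The upper bound in Theorem B

Constants in this proof depend only on $\varepsilon$ and $\delta$. It suffices to show that $\kappa(\alpha,\varepsilon)\le Ce^{-M}$ whenever $M$ is finite and
$$M\le q_n\big(B_n(\alpha)-2\pi(\varepsilon+\delta)\big)$$
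for some $n$. Since $\kappa\le\varepsilon$, we may assume that $M$ is large.

Put $\beta=\beta_{n-1}$ and $\Delta_0=(\varepsilon+\delta/2)/\beta$. Since $q_n\le1/\beta\le2q_n$, inequality (2) gives
$$\Phi(\alpha_n)-C_1\ge2\pi\Delta_0+M+\pi\delta q_n-C\log2q_n-C_1>2\pi\Delta_0+M-C_2$$
for a constant $C_2$. Let $\Delta=\Delta_0+(M-C_2)/2\pi$. Proposition 5.3 provides an $\alpha_n$-bridge $g_\zeta=\mathrm{id}+\tau_\zeta+\varphi_\zeta$ in $\mathbf B_{1/4}(\alpha_n,\Delta)$. Estimating Fourier coefficients gives
$$|\tau_\zeta-\alpha_n|\le e^{-\Delta},\qquad\|\varphi_\zeta\|_{\Delta_0}\le Ce^{-2\pi(\Delta-\Delta_0)}\le C'e^{-M}.$$

Put $\Lambda=q_n+q_{n-1}\tau_\zeta$ and $\vartheta=(p_n+p_{n-1}\tau_\zeta)/\Lambda$. Since $p_{n-1},q_{n-1}\le1/\beta$, both $\beta\Lambda-1$ and $\vartheta-\alpha$ are $O(e^{-\Delta})$. Consider the commuting maps
$$P(z)=\frac{g_\zeta^{q_{n-1}}(\Lambda z)+q_n}{\Lambda},\qquad F(z)=\frac{g_\zeta^{p_{n-1}}(\Lambda z)+p_n}{\Lambda}$$
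on $\{|\operatorname{Re}z|<9\}\cap\Pi_{\varepsilon+\delta/4}$. There $|\operatorname{Im}\Lambda z|\le(\varepsilon+\delta/4+Ce^{-\Delta})/\beta$. We take at most $1/\beta$ iterates, and each changes the imaginary part by $O(e^{-\Delta}+e^{-M})$. For large $M$ all these iterates therefore stay in $\Pi_{\Delta_0}$. It follows that $P-T$ and $F-R_\vartheta$ are $O(e^{-M})$.

Apply Lemma 4.1 with height $\varepsilon$, $w=2$ and $d=\delta/4$. We get a holomorphic family $f_\zeta\in\mathcal D_\varepsilon$ with $\|f_\zeta-R_\vartheta\|_\varepsilon\le Ce^{-M}$. For real $\zeta$,
$$\rho(f_\zeta)=\frac{p_n+p_{n-1}\rho(g_\zeta)}{q_n+q_{n-1}\rho(g_\zeta)}.\tag{9}$$
Thus $f_\zeta$ is an $\alpha$-bridge whose $V_\varepsilon$-components have norm $O(e^{-M})$. Lemma 5.1 finishes the proof. ∎

### 5.3. Proof of the Corollary

By Theorem B, it suffices to show that $S(\cdot,\ell)$ is bounded on $\{B_0\le D\}$ if $2\pi\ell>D-b_*$, and unbounded if $2\pi\ell<D-b_*$.

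Let $B_0(\alpha)\le D$, and let $\alpha'$ have partial quotients $a_1,\dots,a_n,1,1,\dots$. By (1),
$$b_*\le B_0(\alpha')\le D-B_n(\alpha)+C\frac{\log2q_n}{q_n}.$$
If $2\pi\ell>D-b_*$, then $B_n(\alpha)>2\pi\ell$ is possible only for bounded $q_n$. So $S$ is bounded.

If $2\pi\ell<D-b_*$, choose $\alpha$ and $y$ with $2\pi\ell<y<D-B_0(\alpha)$. Let $\alpha^{(n)}$ have partial quotients $a_1,\dots,a_n,\lceil e^{yq_n}\rceil,1,1,\dots$. Then $B_n(\alpha^{(n)})\to y$ and $B_0(\alpha^{(n)})\to B_0(\alpha)+y<D$. Hence $S(\alpha^{(n)},\ell)\to\infty$. ∎

### 5.4. Proof of Theorem C

Let $\alpha\in\mathcal H$, and let $f\in\mathcal D_\varepsilon$ be a circle diffeomorphism with $\rho(f)=\alpha$. By Yoccoz's theorem, $f=\xi R_\alpha\xi^{-1}$ with $\xi$ analytic. The map $g\mapsto\xi^{-1}g\xi$ is holomorphic from a neighbourhood of $f$ to some $\mathcal D_{\varepsilon'}$. Compose it with the function $\mathrm{id}+t+\varphi\mapsto t-t_\alpha(\varphi)$ of Proposition 3.1. The result is an analytic function defining the tongue near $f$. Its derivative along constants is $\int_0^1dx/\xi'>0$, so the implicit function theorem applies.

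Now let $\alpha\notin\mathcal H$. There is $m$ such that the sequence $y_m=0$, $y_{n+1}=r_{\alpha_n}(y_n)$ satisfies $y_n<\Phi(\alpha_n)$ for all $n\ge m$. Since $y_n\to\infty$, we can choose $N$ with $y_N\ge2\pi+C_1+4A'$. Put
$$x_N=2\pi,\qquad x_{n+1}=r_{\alpha_n}(x_n+A'),\qquad D_n=y_n-x_n.$$

*Bridges exist at every level.* On $[2\pi,\infty)$ we have $r_{\alpha_n}'\ge\lambda_n:=\min(2,1/\alpha_n)$. So $D_{n+1}\ge\lambda_n(D_n-A')$ whenever $D_n\ge A'$. We have $1\le\lambda_n\le2$ and $\lambda_n\lambda_{n+1}\ge2$. Therefore $D_n\ge C_1+4A'$ implies
$$D_{n+1}\ge C_1+3A',\qquad D_{n+2}\ge2D_n-4A'\ge D_n.$$
By induction, $x_n<\Phi(\alpha_n)-C_1$ for all $n\ge N$. By Proposition 5.3, each ball $\mathbf B_{1/4}(\alpha_n,x_n/2\pi)$ contains an $\alpha_n$-bridge.

*They accumulate at one map.* Proposition 5.2 maps each of these balls into the preceding one. By Cauchy's estimate it does so with Lipschitz constant at most $1/3$. Their images at level $N$ are nested, and the closures shrink to a point $g_\infty\in\mathcal D_1$. Every neighbourhood of $g_\infty$ contains an $\alpha_N$-bridge. As a limit of real maps in $\mathbf B_{1/4}(\alpha_N,1)$ with rotation number $\alpha_N$, the map $g_\infty$ is a circle diffeomorphism with that rotation number.

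*Return to level $0$.* For $g$ near $g_\infty$, define $P_g=T^{q_N}g^{q_{N-1}}$ and $F_g=T^{p_N}g^{p_{N-1}}$ on a fixed thin strip. The quotient $\mathbb R/P_{g_\infty}$ is a real-analytic circle, so it is analytically diffeomorphic to $\mathbb R/\mathbb Z$. Hence there is an increasing analytic diffeomorphism $Z$ of $\mathbb R$ with $Z^{-1}P_{g_\infty}Z=T$. Put $f_\infty=Z^{-1}F_{g_\infty}Z$, and fix $w>1+\sup_{\mathbb R}|f_\infty-\mathrm{id}|$.

For $g$ near $g_\infty$, Lemma 4.1(a) applies to $Z^{-1}P_gZ$ on a sufficiently thin rectangle. It gives charts $\Xi_g$ with $\Xi_{g_\infty}=\mathrm{id}$. The maps
$$f_g=\Xi_g^{-1}Z^{-1}F_gZ\,\Xi_g$$
are defined on a fixed complex neighbourhood of $[0,1]$, and they commute with $T$ by (3). So $g\mapsto f_g$ is a real holomorphic map into some $\mathcal D_\varepsilon$. The proof of Lemma 4.1(c) gives (9) with $n=N$. Hence every neighbourhood of the circle diffeomorphism $f_\infty$ contains an $\alpha$-bridge. By Lemma 5.1, $t_\alpha$ is not analytic at the corresponding point. ∎

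## 6. The renormalization operator

Fix $\varepsilon>\delta>0$ and a large integer $m$. Constants $C$ depend on $\varepsilon$ and $\delta$, but not on $m$ or $\alpha$. We use Lemma 4.1 with $\Delta=2\varepsilon$, $w=2$ and $d=1$. Let $\Omega$ be a closed disc centred at $0$ that contains $Q(8,1)$, and write $\Pi=\Pi_{\varepsilon/2}$.

### 6.1. Definition

Each choice of $a_1,\dots,a_{m+1}$ determines $p/q=p_m/q_m$ and $p'/q'=p_{m+1}/q_{m+1}$. Let $J$ be the open interval with endpoints $p'/q'$ and $(p+p')/(q+q')$. These intervals are disjoint and cover the irrationals of $(0,1)$. The interval $J$ contains no fraction with denominator at most $q+q'$. For $\alpha\in J$ put
$$l=q\alpha-p,\qquad\vartheta=\frac{q'\alpha-p'}{l}\in(-1,0),\qquad\hat\alpha=1+\vartheta.$$
Then $|l|\le1/q'\le2^{-m/2}$.

Let $\mathcal U_J$ be the open set of $f\in\mathcal D_\varepsilon$ satisfying the following conditions.

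**(i)** $\sup_\Pi|f'-1|<1/2$. In particular, $f$ is injective on $\Pi$.

**(ii)** For $1\le k\le q+q'$ we have $f^k(0)\in\Pi$. For these $k$ and all $j\in\mathbb Z$, the number $\operatorname{Re}f^k(0)-j$ has the sign that $k\alpha-j$ has on $J$.

**(iii)** The number $L=f^q(0)-p$ satisfies $|L|<1/4$, and $f^k(L\Omega)\subset\Pi$ for $0\le k\le q'$.

**(iv)** The commuting maps
$$P(z)=\frac{f^q(Lz)-p}{L},\qquad F(z)=\frac{f^{q'}(Lz)-p'}{L}$$
satisfy $|P-T|_\Delta+|F-R_\vartheta|_\Delta<c_*$ for some $\vartheta\in(-1,0)$.

The sets $\mathcal U_J$ are disjoint. Indeed, of two intervals take one with the smaller $q+q'$. One of its endpoints separates the two intervals, and the corresponding signs in (ii) disagree.

Put $\mathcal U=\bigcup_J\mathcal U_J$ and
$$\mathcal Rf=\mathrm{Gl}(P,F)+1.$$
By Lemma 4.1, $\mathcal R$ is real and holomorphic. Its image is bounded in $\mathcal D_{2\varepsilon}$, and hence relatively compact in $\mathcal D_\varepsilon$. For large $m$ and $\alpha\in J$, we have $R_\alpha\in\mathcal U_J$ and $\mathcal RR_\alpha=R_{\hat\alpha}$. The same formula holds for nearby complex $\alpha$.

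We say that $f$ has the *combinatorics of $\alpha$* if, for every $n\ge0$, the map $\mathcal R^nf$ is defined and lies in the same $\mathcal U_J$ as $\mathcal R^nR_\alpha$.

### 6.2. Proof of Theorem A(a)

We have $|d\hat\alpha/d\alpha|=l^{-2}\ge16$, which gives the expansion.

For the contraction we estimate Birkhoff sums, which avoids any bound on solutions of the cohomological equation. For $k\ge1$ and $n\ge0$,
$$\Big|\sum_{j=0}^{q_n-1}e^{2\pi ijk\alpha}\Big|\le\pi k^2\,2^{-n/2}.\tag{10}$$
If $k\ge q_n$, the sum is at most $q_n\le k^2/q_n$. If $q_i\le k<q_{i+1}$ with $i<n$, it is at most $\pi k\beta_n/(2\beta_i)$, and
$$\beta_n/\beta_i\le2^{-(n-i-1)/2}\le2k\,2^{-n/2}.$$
This proves (10).

Let $v\in V_\varepsilon$, and put $W=\sum_{j<q}v\circ R_{j\alpha}$ and $\widetilde W=\sum_{j<q'}v\circ R_{j\alpha}$. By (10), the derivatives $W'$ and $\widetilde W'$ are bounded on $\Pi$ by $C2^{-m/2}\|v\|_\varepsilon$. Let dots denote derivatives at $R_\alpha$ in the direction $v$. Then
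$$\dot P(z)=\frac{W(lz)-W(0)}l,\qquad\dot F(z)=\frac{\widetilde W(lz)-\vartheta W(0)}l,$$
$$\dot\Xi\circ T-\dot\Xi=\dot P,\qquad D\mathcal R(R_\alpha)v=\dot F+\dot\Xi-\dot\Xi\circ R_\vartheta.$$
By Lemma 4.1(a), $|\dot\Xi|_\Delta\le C_*|\dot P|_\Delta$. So $D\mathcal R(R_\alpha)v$ differs from a constant by at most $C2^{-m/2}\|v\|_\varepsilon$.

It remains to show that $D\mathcal R(R_\alpha)v$ has mean zero. By density we may assume that $v$ is a trigonometric polynomial. Then $v=h\circ R_\alpha-h$ for a trigonometric polynomial $h$ with $h(0)=0$. Put $H(z)=(h(lz)-zh(l))/l$. The formulas above become
$$\dot P=H\circ T-H,\qquad\dot F=H\circ R_\vartheta-H.$$
Thus $G=H-\dot\Xi$ is 1-periodic, and $D\mathcal R(R_\alpha)v=G\circ R_\vartheta-G$ has mean zero.

So $V_\varepsilon$ is invariant, and the norm of the differential on it is at most $C2^{-m/2}\le1/2$. ∎

### 6.3. Conjugacies and recurrence

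Put $s=\delta/4$ and $\theta=\min(s/8,1)$. The next lemma follows the idea of [GY22] that renormalization contracts conjugacies.

**Lemma 6.1.** Let $\alpha\in J$, and let $f$ satisfy (i). Suppose that $f\circ\xi=\xi\circ R_\alpha$, where $\xi\in\mathcal D_s$, $\xi(0)=0$ and $\|\xi-\mathrm{id}\|_s\le\theta$. If $m$ is large, then $f\in\mathcal U_J$. Moreover $\mathcal Rf\circ\hat\xi=\hat\xi\circ R_{\hat\alpha}$ for some $\hat\xi\in\mathcal D_s$ with $\hat\xi(0)=0$, and
$$\|\hat\xi-\mathrm{id}\|_s+\|\mathcal Rf-R_{\hat\alpha}\|_\varepsilon\le\tfrac12\|\xi-\mathrm{id}\|_s.$$

*Proof.* We have $\xi(\Pi_s)\subset\Pi$ and $f^k(0)=\xi(k\alpha)$. The function $\operatorname{Re}\xi$ is increasing on $\mathbb R$ and fixes the integers. This gives (ii).

Next, $L=\xi(l)$, so $|l|/2\le|L|\le2|l|$. Put $\tilde\xi(z)=\xi(lz)/\xi(l)$. By Taylor's formula, on $3\Omega$,
$$|\tilde\xi-\mathrm{id}|\le\nu:=C|l|\,\|\xi-\mathrm{id}\|_s.$$
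For large $m$ this implies $L\Omega\subset\xi(2l\Omega)\subset\xi(\Pi_s)$, which gives (iii). The maps $P=\tilde\xi T\tilde\xi^{-1}$ and $F=\tilde\xi R_\vartheta\tilde\xi^{-1}$ are $O(\nu)$-close to $T$ and $R_\vartheta$. This gives (iv) and $\|\mathcal Rf-R_{\hat\alpha}\|_\varepsilon=O(\nu)$.

Finally, $\hat\xi=\Xi^{-1}\tilde\xi$ fixes $0$, commutes with $T$, is $O(\nu)$-close to the identity, and conjugates $R_{\hat\alpha}$ to $\mathcal Rf$. Since $|l|\le2^{-m/2}$, the estimate follows. ∎

Suppose $f$ satisfies (i) and $k\in\mathbb Z$. We say that $f^k(0)$ *is defined* if there is an orbit segment in $\Pi$, indexed by the integers between $0$ and $k$, that equals $0$ at index $0$. Such a segment is unique by injectivity.

**Lemma 6.2.** If $f$ has the combinatorics of $\alpha$, there are integers $k_N,j_N$ with $|k_N|\to\infty$ such that $f^{k_N}(0)$ is defined and
$$|f^{k_N}(0)+j_N|\le2^{-N},\qquad0<|k_N\alpha+j_N|\le2^{-N}.$$

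*Proof.* Put $g=\mathcal Rf-1$ and $\Psi=L\,\Xi$. The map $\Psi$ is injective, and $|\Psi(z)|\le|z|/2$. On the rectangles of Lemma 4.1,
$$\Psi(z+1)=f^q(\Psi(z))-p,\qquad\Psi(g(z))=f^{q'}(\Psi(z))-p'.$$
All the intermediate iterates lie in $\Pi$, by (iii).

We claim that whenever $z=g^k(0)+j$ is defined and $|\operatorname{Re}z|<5$,
$$\Psi(z)=f^{kq'+jq}(0)-kp'-jp,$$
the right side being defined. This is true for $k=j=0$. By the first identity and the injectivity of $f$, it holds for one admissible $j$ exactly when it holds for all of them. Choose $j$ with $0\le\operatorname{Re}z<1$. The second identity then shows that it holds for $k$ exactly when it holds for $k+1$, provided both iterates are defined. The claim follows by induction on $|k|$.

Start with the point $1=(\mathcal R^Nf)^0(0)+1$ and apply the claim $N$ times. We obtain a point $f^{k_N}(0)+j_N$ whose modulus lies in $(0,2^{-N}]$. The integers $k_N,j_N$ depend only on the combinatorics, so the same conclusion holds for $R_\alpha$. It forces $|k_N|\to\infty$. ∎

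The next argument is similar to one in [GY26].

**Lemma 6.3.** If $\varphi\in V_\varepsilon$ is real, $t\in\mathbb C$, and $f=\mathrm{id}+t+\varphi$ has the combinatorics of $\alpha$, then $t=t_\alpha(\varphi)$.

*Proof.* By (i), for $z\in\Pi$ the number $\operatorname{Im}(f(z)-t)$ lies between $\frac12\operatorname{Im}z$ and $\frac32\operatorname{Im}z$. Suppose $\operatorname{Im}t>0$. Then $\operatorname{Im}f^k(0)\ge\operatorname{Im}t$ for $k>0$, and $\operatorname{Im}f^k(0)\le-\frac23\operatorname{Im}t$ for $k<0$. This contradicts Lemma 6.2. The case $\operatorname{Im}t<0$ is symmetric. So $t$ is real, and Lemma 6.2 gives $\rho(f)=\alpha$. ∎

### 6.4. Proof of Theorem A(b)

Apply Proposition 3.1 with $\ell=\varepsilon-\delta$ and the above $\theta$. Decrease $c$ so that (i) holds on $\mathcal V_\alpha$. Lemma 6.1 then applies to every $f\in\mathcal V_\alpha$. By Cauchy's estimate $\mathcal Rf$ again satisfies (i), so the lemma can be iterated. This proves the convergence estimate and the implication 1 ⇒ 2.

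Now apply Proposition 3.1 with both $\ell$ and $\delta$ replaced by $\varepsilon/8$, and with $\theta$ small. For $f=\mathrm{id}+t+\varphi$ near $R_\alpha$, the map $f_*=\mathrm{id}+t_\alpha(\varphi)+\varphi$ is linearized by a univalent map $\xi_*$ that is close to the identity on $\Pi_{3\varepsilon/4}$. This proves 1 ⇒ 3 and the last assertion of (b).

For the converses we use Risler's uniqueness argument (see [GY22]). We may assume that $\xi_*^{-1}$ is defined on $\Pi_{2\varepsilon/3}$, with derivative within $1/2$ of $1$. Put $\tau=t-t_\alpha(\varphi)$. Whenever $z,f(z)\in\Pi$,
$$|\xi_*^{-1}(f(z))-\xi_*^{-1}(z)-\alpha-\tau|\le|\tau|/2.$$
Along any orbit segment in $\Pi$ we therefore have
$$|f^k(z)-z-k\alpha|\ge|k||\tau|/2-C.$$
Condition 3 provides arbitrarily long segments on which the left side is bounded. So does condition 2, by Lemma 6.2. In both cases $\tau=0$. ∎

### 6.5. Proof of Theorem A(c)

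Suppose that such a submanifold $\mathcal M$ exists. After shrinking, it is connected and is the zero set of a holomorphic function $G$ near $R_\alpha$. The sets $\mathcal U_J$ are open and disjoint, so every point of $\mathcal M$ has the combinatorics of $\alpha$.

By Lemma 6.3, for small real $\varphi$ the function $t\mapsto G(\mathrm{id}+t+\varphi)$ can vanish near $\alpha$ only at $t_\alpha(\varphi)$. For $\varphi=0$ it therefore has an isolated zero at $\alpha$, of some multiplicity $k\ge1$. Integrating over a small circle around $\alpha$, we get for small real $\varphi$
$$t_\alpha(\varphi)=\frac1{2\pi ik}\oint t\,\frac{\partial_tG(\mathrm{id}+t+\varphi)}{G(\mathrm{id}+t+\varphi)}\,dt.$$
The right side is holomorphic in $\varphi$ near $0$. Thus $\kappa(\alpha,\varepsilon)>0$, and $\alpha$ is Brjuno by Theorem B. ∎
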